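\documentclass{amsart}
\title{The admissible dual of Neretin's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ca}{\mathfrak{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{C}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\tn}{\otimes}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem \ref{thm:coh}}
\newtheorem*{thmB}{Theorem \ref{thm:main}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
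\newtheorem{nonex}[thm]{Nonexample}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We classify the irreducible admissible representations of Neretin's groups of almost automorphisms of regular trees. Adapting Rubin's approach to coherence for normed symmetric monoidal categories, we identify smooth representations with modules over the linear tensor category generated by an object $x$ and an isomorphism $x\cong\Sym^d x$. We then prove that admissibility forces $x$ to behave like a super vector space of dimension $(1|1)$ or $(0|d+1)$. When $d$ is even, every irreducible admissible representation is a quotient of an exterior power of a module of densities. When $d$ is odd, there is exactly one further family, indexed by bilinear forms in $d+1$ variables and representations of their stabilizers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

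Neretin's group consists of the homeomorphisms of the boundary of a regular tree that are locally given by isomorphisms of subtrees. It was introduced as a combinatorial counterpart of the diffeomorphism group of the circle \cite{Neretin}, and it has become a basic example of a simple, compactly generated, totally disconnected group \cite{Kapoudjian}, \cite{CdM}. Unlike the simple $p$-adic groups, it contains no lattice \cite{BCGM}.

Its representations are much less well understood. Neretin constructed several series of them \cite{Neretin}. Caprace, Le Boudec, and Matte Bon proved that the group is not of type I \cite{CLM}, so a list of all irreducible unitary representations is out of reach. The usual response is to impose a finiteness condition. For the Virasoro algebra, one asks for finite-dimensional weight spaces. Mathieu's solution of Kac's conjecture \cite{Mathieu} says that the irreducible modules are then highest weight modules, lowest weight modules, or subquotients of modules of tensor densities.

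For a totally disconnected group, the corresponding condition is \emph{admissibility}: every vector is fixed by an open subgroup, and every compact open subgroup has a finite-dimensional space of fixed vectors. In this paper, we solve the resulting classification problem for the groups $N_{d,r}$ of almost automorphisms of a forest of $r$ rooted $d$-ary trees. The group attached to the $(d+1)$-regular tree is $N_{d,2}$. We know of no earlier solution for any value of $d$.

Our starting point comes from equivariant category theory. In \cite{Rubin}, Rubin studies symmetric monoidal categories with extra operations, called norms, that have prescribed symmetries. He ties each norm to the ordinary tensor product by one map, its \emph{untwistor}, imposes one equivariance axiom on that map, and proves that nothing more is needed. The proof treats composite operations as formal terms and removes the norms from a term one at a time, in an order that does not matter. What remains is governed by the symmetric groups.

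The same pattern occurs in Neretin's group. A vertex of the tree is assembled from its $d$ children by a $\Sigma_d$-invariant operation, and passing to the children untwists that operation. After linearization, the untwistor becomes an isomorphism $x\cong\Sym^d x$. Let $\HH$ be the linear tensor category freely generated by an object $x$ and such an isomorphism. We do not use Rubin's theorem itself, but his method gives the following presentation.

\begin{thmA}
The category of smooth representations of $N_{d,r}$ is equivalent to the category of $\HH$-modules of class $r$. Admissible representations correspond to modules with finite-dimensional values.
\end{thmA}

In particular, every finite-dimensional super vector space $E$ with an isomorphism $\theta:E\to\Sym^dE$ gives an admissible representation. One solution has dimension $(1|1)$. It produces the exterior powers $\Lambda^kI_z$ of the modules $I_z$ of locally constant densities on the boundary. If $d$ is odd, there is another solution of dimension $(0|d+1)$, and then $\theta$ is a nondegenerate bilinear form on $E$ with values in $\det E$. This solution decomposes under the stabilizer $G_\theta\subset GL(E)$ into representations $B(\theta,\rho)$, which we have not seen elsewhere. Our main result is that these two constructions account for everything.

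\begin{thmB}
Up to isomorphism, the following is a complete list, without repetitions, of the irreducible admissible complex representations of $N_{d,r}$.
\begin{enumerate}
\item The unique irreducible quotient $J(k,z)$ of $\Lambda^kI_z$, for $k\geq1$ and $z\in\CC^\times$.
\item If $d$ is odd, the representations $B(\theta,\rho)$, where $\theta$ runs over representatives of the closed $GL(E)$-orbits of nondegenerate forms, and $\rho$ runs over the irreducible rational representations of $G_\theta$ of class $r$.
\end{enumerate}
\end{thmB}

For even $d$, it follows that the only irreducible admissible unitary representations are the trivial one and the exterior powers of the unitary principal series (Corollary \ref{cor:unitary}).

The difficulty is that an $\HH$-module need not be a monoidal functor, so there is no vector space $E$ to begin with. The main step is Proposition \ref{prop:bound}, which bounds the dimensions of the simple $\End(x)$-modules occurring anywhere in an admissible module. This forces some Schur functor of $x$ to vanish. From there, the isomorphism $x\cong\Sym^dx$ leaves only two possibilities.

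Several ingredients have precedents. Jones \cite{Jones} built representations of Thompson's groups as direct limits over trees, starting from an isometry $H\to H\tn H$. Fiore and Leinster \cite{FL} characterized Thompson's group $F$ by means of an isomorphism $x\cong x\tn x$. Theorem \ref{thm:coh} is a relative of both results. The use of vanishing Schur functors as a finiteness condition is due to Deligne \cite{Deligne}.

\subsection*{Organization}
We prove the coherence theorem in \S\ref{sec:coh} and construct representations in \S\ref{sec:ex}. The classification is stated in \S\ref{sec:main}. In \S\ref{sec:pf}, we prove the uniform bound, divide the irreducible modules into two types, and classify the first type. The second type is treated in \S\ref{sec:col}.

\subsection*{Conventions}
We fix $d\geq2$ and work over $\CC$. For a partition $\lambda$, we write $S_\lambda$ for the Schur functor and $[\lambda]$ for the Specht module. A \emph{hook} is a partition that does not contain $(2,2)$. Schur functors of super vector spaces are formed with the sign rule. We abbreviate $x^{\tn m}$ to $x^m$.

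\section{The coherence theorem}\label{sec:coh}

In this section, we translate smooth representations into linear algebra. We first describe the terms on which Neretin's group acts.

\subsection{Preliminaries on terms and bases}
Let $\Ca=\{1,\dots,d\}^{\mathbb N}$ be the boundary of the rooted $d$-ary tree. Let $W$ be the automorphism group of this tree, so that $W=W\wr\Sigma_d$, and let $W_n\subset\Sigma_{d^n}$ be its image on the $n$th level. Put $\Ca_r=\{1,\dots,r\}\times\Ca$. A map $\Ca_m\to\Ca_r$ is \emph{piecewise $W$} if, near each point, it has the form $(i,u\xi)\mapsto(i',u'w(\xi))$ for some finite words $u,u'$ and some $w\in W$.

The group $N=N_{d,r}$ consists of the piecewise $W$ homeomorphisms of $\Ca_r$, topologized so that $W^r$ is compact and open. Up to isomorphism it depends only on $r$ modulo $d-1$, so we assume $1\leq r\leq d-1$.

\begin{defn}
A \emph{term} is a coset $t=\varphi W$, where $\varphi:\Ca\to\Ca_r$ is a piecewise $W$ injection. Terms are \emph{disjoint} if their images are. The \emph{children} of $t$ are the $d$ terms represented by the maps $\xi\mapsto\varphi(a\xi)$, for $1\leq a\leq d$. They form a well-defined unordered set. Iterating gives the \emph{descendants of depth $n$}.

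A \emph{basis} is a finite set of terms whose images partition $\Ca_r$. To \emph{split} a term of a basis is to replace it by its children. We write $y\leq y'$ if $y'$ is obtained from $y$ by repeated splitting, and we write $y_n$ for the basis of all depth $n$ descendants of terms of $y$.
\end{defn}

A term $t=\varphi W$ determines a subgroup $W_t=\varphi W\varphi^{-1}$ of $N$, which acts trivially off the image of $t$. Put $U_y=\prod_{t\in y}W_t$. The following facts are immediate from the definitions and the compactness of $\Ca$.
\begin{enumerate}[label=(B\arabic*)]
\item For each basis $y$, the sequence $y_n$ is cofinal in the poset of all bases. The compact open subgroups $U_y$ form a neighborhood basis of the identity.
\item The cardinalities of bases are the positive integers congruent to $r$ modulo $d-1$. Every bijection $y\to y'$ of bases is induced by an element of $N$, which is unique modulo $U_y$.
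\item Every finite set of disjoint terms is contained in a basis, and any $d$ disjoint terms are the children of some term.
\end{enumerate}

\subsection{Modules and the untwistor}

\begin{defn}
Consider the $\CC$-linear symmetric monoidal category freely generated by an object $x$ and morphisms $s:x\to x^d$ and $\bar s:x^d\to x$, subject to
\[
\bar ss=1\qquad\text{and}\qquad s\bar s=\frac1{d!}\sum_{\sigma\in\Sigma_d}\sigma .
\]
Let $\HH$ be its completion under finite direct sums and retracts. An \emph{$\HH$-module of class $r$} is a linear functor $M$ from $\HH$ to vector spaces such that $M(x^m)=0$ unless $m>0$ and $m\equiv r$ modulo $d-1$.
\end{defn}

Thus $s$ is an isomorphism $x\cong\Sym^dx$. It plays the role of the untwistor, and the identity $\sigma s=s$ plays the role of twisted equivariance. Write $\Omega_n$ for the $n$-fold composite of $\Sym^d$, so that $\Omega_n(X)=(X^{\tn d^n})^{W_n}$. Applying $s$ to every factor $n$ times in succession gives a map $s_n:x\to x^{d^n}$, which is an isomorphism onto $\Omega_n(x)$.

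Unwinding the presentation, a module of class $r$ consists of two pieces of data. The first is a functor $y\mapsto M(y)$ on the groupoid of nonempty finite sets of cardinality congruent to $r$. The second is a map $s_t:M(y)\to M(y')$ whenever $y'$ is obtained from $y$ by replacing an element $t$ with a $d$-element set $T$. These maps are natural in bijections and satisfy:
\begin{enumerate}[label=(\roman*)]
\item $s_t$ is an isomorphism onto the $\Sigma_T$-invariants;
\item $s_ts_{t'}=s_{t'}s_t$ for $t\neq t'$ in $y$.
\end{enumerate}
Indeed, (i) says that $\bar s$ exists, and the interchange laws involving $\bar s$ follow from (ii) by inverting $s$.

\begin{thm}\label{thm:coh}
The category of smooth representations of $N_{d,r}$ is equivalent to the category of $\HH$-modules of class $r$. Admissible representations correspond to modules with finite-dimensional values.
\end{thm}

\begin{proof}
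Given a smooth representation $V$, put $M(y)=V^{U_y}$ for each basis $y$. By (B2), this defines a functor on finite sets of the required cardinalities. Let $s_t$ be the inclusion of fixed spaces associated to splitting $t$. Condition (i) holds because $W=W\wr\Sigma_d$, and (ii) is clear.

Conversely, let $M$ be a module and let $y\leq y'$ be bases. A sequence of splittings from $y$ to $y'$ gives an injection $M(y)\to M(y')$. Any two such sequences split the same terms, and they differ by repeatedly exchanging consecutive splittings of disjoint terms. By (ii), they give the same map. We obtain an $N$-equivariant diagram on the directed poset of bases, and hence a representation
\[
V=\colim_y M(y).
\]
The group $U_y$ fixes $M(y)$, so $V$ is smooth. It acts on $M(y_n)$ through the product of $|y|$ copies of $W_n$, and the invariants are $M(y)$ because $s_n$ identifies $x$ with $\Omega_n(x)$. By (B1), we have $V^{U_y}=M(y)$. The two constructions are therefore mutually inverse, and the last assertion follows from (B1).
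\end{proof}

\begin{rem}\label{rem:two}
Bases with at least two terms are cofinal. To specify a subrepresentation or a homomorphism, it is therefore enough to specify it on the spaces $M(x^m)$ with $m\geq2$, compatibly with permutations and with $s$.
\end{rem}

From now on, we pass freely between a representation $V$ and its module $M$, and we regard each $M(y)$ as a subspace of $V$.

\section{Tensor representations}\label{sec:ex}

A super vector space $E$ with an even isomorphism $\theta:E\to\Sym^dE$ determines a module $y\mapsto E^{\tn y}$. We examine two finite-dimensional solutions.

\subsection{Exterior powers of densities}
If $E=\CC^{1|1}$, then $E^{\tn y}$ is the exterior algebra on the permutation module $\CC^y$. Its homogeneous components have the following description.

\begin{const}
For $z\in\CC^\times$, let $I_z$ be the vector space generated by symbols $e_t$, one for each term, subject to the relations
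\[
e_t=z\sum_{t'\text{ a child of }t}e_{t'} .
\]
Then $I_z=\colim_y\CC^y$. For example, $I_1$ is the space of locally constant functions on $\Ca_r$. The $\Sigma_d$-invariants of $\Lambda^i\CC^d$ are one-dimensional for $i\leq1$ and zero for $i\geq 2$. Hence $y\mapsto\Lambda^k\CC^y$ satisfies (i) and (ii), and the corresponding representation $\Lambda^kI_z$ is admissible.
\end{const}

Put $\omega_y=\sum_{t\in y}e_t$, and let $\epsilon_y:\CC^y\to\CC$ send every $e_t$ to $1$. If $z=1$, then $\omega=\omega_y$ is independent of $y$. If $z=1/d$, then the $\epsilon_y$ assemble to an invariant functional $\epsilon$.

\begin{prop}\label{prop:J}
Let $k\geq1$. If $z\notin\{1,1/d\}$, then $\Lambda^kI_z$ is irreducible. Otherwise it has exactly one nonzero proper subrepresentation. Its unique irreducible quotient $J(k,z)$ is given in the exceptional cases by
\[
J(k,1)=\Lambda^k(I_1/\CC\omega)\qquad\text{and}\qquad J(k,1/d)=\Lambda^{k-1}\ker\epsilon .
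\]
The representations $J(k,z)$ are pairwise nonisomorphic.
\end{prop}

\begin{proof}
Let $|y|>2k$. As a representation of $\Sigma_y$, the space $\Lambda^k\CC^y$ is the sum of the irreducibles
\[
P_y=\omega_y\wedge\Lambda^{k-1}\CC^y\qquad\text{and}\qquad R_y=\Lambda^k\ker\epsilon_y,
\]
which are hooks with $k$ and $k+1$ rows. A nonzero proper submodule takes the value $P_y$ or $R_y$ for all large $y$. Let $y'$ be obtained by splitting $t\in y$. The $\Sigma_d$-invariants of $P_{y'}$ and $R_{y'}$ have dimensions $\binom{|y|-1}{k-1}$ and $\binom{|y|-1}{k}$. These numbers differ, so by (i) the same choice is made for $y$ and $y'$.

Write $\sigma$ for the sum of the $e_{t'}$ over the children of $t$. Then $\omega_y=\omega_{y'}+(z-1)\sigma$, and $P_{y'}$ is the kernel of $\omega_{y'}\wedge(-)$. Hence $P_y\subset P_{y'}$ exactly when $z=1$. Similarly, $\epsilon_{y'}$ restricts to $\epsilon_y+(dz-1)e_t^*$ on $\CC^y$, so $R_y\subset R_{y'}$ exactly when $z=1/d$. This proves everything but the last assertion.

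Comparing $\Sigma_y$-types leaves two possible coincidences: $J(k,z)\cong J(k,z')$ with $z,z'\notin\{1,1/d\}$, and $J(k,1)\cong J(k+1,1/d)$. Either one gives a nonzero map $f:\Lambda^kI_z\to\Lambda^kI_{z'}$ with $z'\neq1$. It suffices to show that this forces $z=z'$.

Let $T$ be a set of $k$ terms in a basis $y$ with $|y|\geq k+2$, and let $e_T$ be the wedge product of the corresponding generators. Then $f(e_T)$ is fixed by $U_y$ and by the permutations of $y\setminus T$. It therefore has the form $ce_T+\omega_{y\setminus T}\wedge\xi$ with $\xi\in\Lambda^{k-1}\CC^T$. Split one term of $y\setminus T$ and apply the same invariance in the new basis. This gives $(z'-1)\xi=0$, so $f(e_T)=ce_T$. By equivariance, $c$ is independent of $T$, and $c\neq0$ because the $e_T$ span. Splitting a term of $T$ now gives $z=z'$.
\end{proof}

Note that $J(1,1/d)$ is the trivial representation.

\begin{nonex}
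The representation $\Sym^2I_1$ is not admissible. For each $n$, it contains the indicator function of the set of pairs of points that lie in the same tree and separate at level $n$. These functions are linearly independent and fixed by $W^r$. A version of this count will drive the proof of the classification.
\end{nonex}

\subsection{Bilinear forms}\label{subsec:forms}
Now let $d$ be odd, and let $E$ be purely odd of dimension $d+1$. Then $E'=\Sym^dE$ is again purely odd of dimension $d+1$. As a representation of $G=GL(E)$, it is $E^*\tn\det E$. Let $\BB$ be the affine $G$-variety of isomorphisms $E\to E'$, that is, of nondegenerate bilinear forms on $E$ with values in $\det E$.

\begin{const}
Let $\theta\in\BB$. Its stabilizer $G_\theta$ contains the scalars $\zeta$ with $\zeta^{d-1}=1$. A rational representation $\rho$ of $G_\theta$ is \emph{of class $r$}, for $r\in\mathbb Z$, if each such $\zeta$ acts as $\zeta^r$. For an irreducible $\rho$ of class $r$, let $B(\theta,\rho)$ be the admissible representation whose module is
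\[
y\mapsto\Hom_{G_\theta}(\rho,E^{\tn y}),
\]
with $s$ induced by $\theta$.
\end{const}

\section{The classification theorem}\label{sec:main}

We now state the main result. Its ingredients are proved in the next two sections.

\begin{thm}\label{thm:main}
Up to isomorphism, the following is a complete list, without repetitions, of the irreducible admissible complex representations of $N_{d,r}$.
\begin{enumerate}
\item The unique irreducible quotient $J(k,z)$ of $\Lambda^kI_z$, for $k\geq1$ and $z\in\CC^\times$.
\item If $d$ is odd, the representations $B(\theta,\rho)$, where $\theta$ runs over representatives of the closed $G$-orbits in $\BB$, and $\rho$ runs over the irreducible rational representations of $G_\theta$ of class $r$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Propositions \ref{prop:J}, \ref{prop:dich}, \ref{prop:hook}, \ref{prop:cols}, and \ref{prop:sheaves}. The two families do not overlap, because partitions with arbitrarily long first row occur in the module of $J(k,z)$, while those occurring in the module of $B(\theta,\rho)$ have at most $d+1$ columns.
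\end{proof}

\begin{cor}\label{cor:unitary}
Let $d$ be even. The irreducible unitary representations of $N_{d,r}$ in which every compact open subgroup has a finite-dimensional fixed space are the trivial representation and the Hilbert space completions of $\Lambda^kI_z$, for $k\geq1$ and $|z|=d^{-1/2}$.
\end{cor}

\begin{proof}
The smooth vectors of such a representation form an irreducible admissible representation, which is isomorphic to its Hermitian contragredient. Put $z^*=1/(d\bar z)$. Declaring the $e_t$, for $t\in y$, to be dual bases defines an invariant perfect sesquilinear pairing of $I_z$ with $I_{z^*}$. Thus the Hermitian contragredient of $J(k,z)$ is $J(k,z^*)$ if $z\notin\{1,1/d\}$, and that of $J(k,1)$ is $J(k+1,1/d)$. By Proposition \ref{prop:J}, only the trivial representation and the cases $z=z^*$ remain. In the latter cases, the pairing is positive definite.
\end{proof}

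\section{The proof of the classification theorem}\label{sec:pf}

Throughout this section, $M$ is a nonzero admissible module of class $r$. We study it through the partitions that occur in the representations $M(x^m)$ of the symmetric groups.

\subsection{Shapes}

\begin{defn}
We say that $M$ \emph{kills} an object $X$ if $M(X\tn x^k)=0$ for all $k\geq0$. In this case, $M$ factors through the quotient of $\HH$ by the tensor ideal generated by $X$. Let $\YY$ be the set of partitions $\lambda$ such that $M$ does not kill $S_\lambda x$.
\end{defn}

For a super vector space $E$ of dimension $(p|q)$, let $v_E(\lambda)=v_{p|q}(\lambda)$ be the number of boxes of $\lambda$ that lie outside both the first $p$ rows and the first $q$ columns. Recall that $S_\lambda E\neq0$ if and only if $v_E(\lambda)=0$ \cite{BR}, \cite[\S1]{Deligne}. In particular, $S_\lambda\CC^{1|1}\neq0$ exactly when $\lambda$ is a hook.

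\begin{lem}\label{lem:shapes}\
\begin{enumerate}
\item The set $\YY$ is infinite and is closed under passing to subdiagrams.
\item We have $\lambda\in\YY$ if and only if some constituent $S_\mu$ of $S_\lambda\circ\Sym^d$ has $\mu\in\YY$.
\item If $S_\mu$ is a constituent of $S_\lambda\circ\Sym^d$, then $v_E(\mu)\geq v_{\Sym^dE}(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $s$ is injective, $M(x^m)\neq0$ for infinitely many $m$. If $\kappa\subset\lambda$, then $S_\lambda x$ is a retract of $S_\kappa x\tn x^{|\lambda|-|\kappa|}$. This proves (1). Part (2) holds because $S_\lambda x\cong S_\lambda(\Sym^dx)$.

For (3), the decomposition
\[
S_\lambda(E\oplus Z)=\bigoplus_{\kappa\subset\lambda}S_\kappa E\tn S_{\lambda/\kappa}Z
\]
shows that $v_E(\lambda)$ is the lowest degree occurring in the polynomial functor $Z\mapsto S_\lambda(E\oplus Z)$. Now observe that $\Sym^d(E\oplus Z)$ is the sum of $\Sym^dE$ and terms of positive degree in $Z$.
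\end{proof}

\subsection{A uniform bound}
Put $A=\End(x)$. For each object $X$, the space $M(x\tn X)$ is a finite-dimensional $A$-module. Let $\rk X$ be the largest dimension of one of its simple subquotients, or $0$ if it vanishes. If $X$ is a retract of a finite sum of copies of $X'$, then $\rk X\leq\rk X'$.

We shall use the following standard fact. If $e$ is an idempotent of an algebra $R$, then $P\mapsto eP$ is exact, and it takes a simple $R$-module either to zero or to a simple $eRe$-module.

\begin{lem}\label{lem:merge}
Put $w=\Sym^{d-1}x$. If $\rk(w\tn X)>d$, then $\rk X\geq\rk(w\tn X)$.
\end{lem}

\begin{proof}
Let $R=\End(x^d)$ and $P=M(x^d\tn X)$. Let $e\in R$ be the symmetrizer of all $d$ factors, and let $e'$ be the symmetrizer of the last $d-1$. The maps $s$ and $\bar s$ identify $A$ with $eRe$ and $M(x\tn X)$ with $eP$. On the other hand, $M(x\tn w\tn X)=e'P$, with $A$ acting on the first factor.

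Let $F_1$ be a simple $A$-subquotient of $e'P$ of dimension $n>d$. Choose a simple $R$-subquotient $Q$ of $P$ such that $F_1$ occurs in $e'Q$. Since $eQ$ is zero or a simple subquotient of $eP$, it suffices to prove that $\dim eQ\geq n$.

Restrict $Q$ to the algebra $A^{\tn d}\rtimes\Sigma_d$, and choose a simple subquotient $Q'$ such that $F_1$ occurs in $e'Q'$. By Clifford theory for wreath products \cite{Macdonald},
\[
Q'\cong\operatorname{Ind}_{\prod_i\Sigma_{k_i}}^{\Sigma_d}\ \bigotimes_i\big(F_i^{\tn k_i}\tn[\pi_i]\big),
\]
where the $F_i$ are distinct simple $A$-modules and $\pi_i$ is a partition of $k_i\geq1$. The $F_1$-isotypic part of $e'Q'$ is
\[
F_1\tn S_{\pi_1/(1)}F_1\tn\bigotimes_{i>1}S_{\pi_i}F_i .
\]
Hence $S_{\pi_i}F_i\neq0$ for all $i>1$. Since $1\leq|\pi_1|<n$, the space $S_{\pi_1}F_1$ is a nontrivial irreducible representation of $SL_n$, and so it has dimension at least $n$. Therefore $eQ'\cong\bigotimes_iS_{\pi_i}F_i$ has dimension at least $n$.
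\end{proof}

\begin{prop}\label{prop:bound}
Let $C=\max(d,\dim M(x^r))$. Then $\rk x^k\leq C$ for all $k\geq0$. Moreover,
\[
\dim\,[\nu]^{W_n}\leq C\qquad\text{for every }\nu\in\YY\text{ with }|\nu|=d^n .
\]
\end{prop}

\begin{proof}
We may assume that $k=m+r-1$, where $m$ is a nonnegative multiple of $d-1$. Put $l=dm/(d-1)$. Every constituent of $(\Sym^d)^{\tn m}$ has $dm$ boxes and at most $m\leq l$ rows. It therefore dominates the rectangle $((d-1)^l)$ and occurs in $(\Sym^{d-1})^{\tn l}$. Thus $x^m\cong(\Sym^dx)^{\tn m}$ is a retract of a finite sum of copies of $w^{\tn l}$, and
\[
\rk x^k\leq\rk(w^{\tn l}\tn x^{r-1}).
\]
If the right side exceeds $d$, then $l$ applications of Lemma \ref{lem:merge} bound it by $\rk x^{r-1}\leq\dim M(x^r)$.

Now suppose that $\nu\in\YY$ and $|\nu|=d^n$. For some $k$, the $\End(x^{d^n})$-module $M(x^{d^n}\tn x^k)$ has a simple subquotient $Q$ containing $[\nu]$. Let $e$ be the averaging idempotent of $W_n$. The isomorphism $x\cong\Omega_n(x)$ shows that $eQ$ is zero or a simple $A$-subquotient of $M(x\tn x^k)$. Hence $\dim\,[\nu]^{W_n}\leq\dim eQ\leq C$.
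\end{proof}

\subsection{Two types of module}

\begin{prop}\label{prop:dich}
If $M$ is irreducible, then it kills $S_{(2,2)}x$, or it kills $\Sym^cx$ for some $c$.
\end{prop}

\begin{proof}
The group $W_n$ has one orbit on points and $n$ orbits on two-element subsets. Therefore $[(d^n-2,2)]^{W_n}$ has dimension $n-1$ for $n\geq2$. By Proposition \ref{prop:bound}, we can fix $n$ such that $(d^n,2)\notin\YY$.

Write $\Omega_n=\Omega'\oplus\Sym^{d^n}$. Both $\Omega_n$ and $\Sym^{d^n}$ take $\CC^{1|1}$ to a space of dimension $(1|1)$, so $\Omega'$ has no hook constituent. We obtain a decomposition
\[
x=x'\oplus x'',\qquad x'\cong\Omega'(x),\qquad x''\cong\Sym^{d^n}x .
\]
Every constituent of $\Omega'\tn\Sym^{d^n}$ contains $(d^n,2)$, so $M$ kills $x'\tn x''$. Consequently
\[
M(x^m)=M(x'^{\,m})\oplus M(x''^{\,m}),
\]
and the projection onto the first summand may be computed on any single tensor factor. For $m\geq2$, this projection commutes with permutations and with $s$. By Remark \ref{rem:two} and irreducibility, one of the two summands vanishes for all $m\geq2$.

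If the second summand vanishes, then $M$ kills $x''\tn x$, and hence it kills $\Sym^{d^n+1}x$. If the first summand vanishes, then
\[
M(S_{(2,2)}x\tn x^k)=M(S_{(2,2)}x''\tn x^k).
\]
No constituent of $S_{(2,2)}\circ\Sym^{d^n}$ is a hook, because this functor vanishes on $\CC^{1|1}$. Every constituent has first row of length at least $d^n$, because it occurs in $(\Sym^{d^n})^{\tn4}$. So all of them contain $(d^n,2)$, and $M$ kills $S_{(2,2)}x$.
\end{proof}

\subsection{Modules of hook type}
For the rest of this section, $M$ is irreducible and kills $S_{(2,2)}x$, and $V$ is the corresponding representation. Let $\QQ$ be the quotient of $\HH$ by the tensor ideal generated by $S_{(2,2)}x$. We begin with three observations.
\begin{enumerate}[label=(H\arabic*)]
\item In $\QQ$, the map $s_n$ identifies $x$ with $\Sym^{d^n}x$. Hence a vector of $V$ that is fixed by $W_t$ is fixed by all permutations of the depth $n$ descendants of $t$.
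\item The functor $\Lambda^K\circ\Omega_n$ has exactly one hook constituent, and this hook has $K$ rows.
\item If $l$ is a positive multiple of $d-1$, then $\Sym^lx$ is a retract of $x^{2d-2}$ in $\QQ$.
\end{enumerate}
The first follows from the decomposition of $\Omega_n$ used above. For the second, evaluate on $\CC^{1|1}$ and grade by the degree in the odd generator. A hook with $j$ rows gives a two-dimensional space in degrees $j-1$ and $j$, and $\Lambda^K\circ\Omega_n$ gives a two-dimensional space in degrees $K-1$ and $K$.

For the third, Pieri's rule gives $\Sym^ax\tn\Sym^bx\cong S_{(a+b)}x\oplus S_{(a+b-1,1)}x$ in $\QQ$ for all $a,b\geq1$. Therefore, when $l\geq2$,
\[
x\tn\Sym^{l-1}x\cong\Sym^dx\tn\Sym^{l-1}x\cong x\tn\Sym^{l+d-2}x .
\]
The object on the left has $\Sym^lx$ as a retract, and it depends only on $l$ modulo $d-1$. This proves (H3) for $l\geq2$. If $l=1$, then $d=2$, and $x$ is a retract of $x^2$.

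\begin{lem}\label{lem:leg}
The module $M$ kills $\Lambda^Kx$ for some $K$.
\end{lem}

\begin{proof}
For disjoint terms $t_1,\dots,t_K$, let $\Alt(t_1,\dots,t_K)$ be the operator on $V$ that averages over $\prod_iW_{t_i}$ and then antisymmetrizes the $t_i$. For fixed $K$, the common kernel of these operators is a subrepresentation. It is enough to show that it is nonzero for some $K$.

Fix a nonzero vector $v\in M(y)$. Put
\[
g=|y|,\qquad k=1+\dim M(x^{g+4d-4}),\qquad K=gk,
\]
and choose $h\geq1$ with $d^h\geq k$. Suppose for contradiction that $\Alt(t_1,\dots,t_K)v\neq0$.

\emph{Step 1.} Let $y'$ be the set of depth $n$ descendants of the $t_i$. For large $n$, every element of $y'$ is a descendant of a term of $y$, of depth greater than $h$. By (H2), the vector $v$ has a nonzero component in a representation of $\Sigma_{y'}$ with $K$ rows. The sum of the antisymmetrizers of all $K$-element subsets of $y'$ is central, and it acts on that representation by a positive scalar. Hence one of these antisymmetrizers does not annihilate $v$.

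Among the $K$ terms involved, some $k$ descend from the same $t\in y$. After renaming, we have
\[
\Alt(t_1,\dots,t_k)v\neq0,
\]
where $t_i$ is a descendant of $t$ of depth $h+n_i$ and $n_i\geq1$. By (H1), this condition depends only on the depths, and it fails if two of the depths are equal. We may therefore assume that the $t_i$ lie below distinct depth $h$ descendants of $t$.

\emph{Step 2.} Using (H1), regard $v$ as an element of $M(\Sym^{d^h}x\tn x^{g-1})$. For each $n\geq1$, choose a split monomorphism $\iota_n:\Sym^{d^n-1}x\to x^{2d-2}$ as in (H3), and form the composite
\[
f_n:\ x\xrightarrow{\ s_n\ }x\tn\Sym^{d^n-1}x\xrightarrow{\ 1\tn\iota_n\ }x\tn x^{2d-2}.
\]
Given positive integers $m_1,\dots,m_k$, apply $f_{m_i}$ to the $i$th factor of $\Sym^{d^h}x$ for each $i\leq k$, and then antisymmetrize the first outputs of these $k$ maps. Call the resulting vector $v(m_1,\dots,m_k)$. The $\iota_n$ are split monomorphisms on factors that are not being antisymmetrized. By Step 1, it follows that $v(n_1,\dots,n_k)\neq0$, while $v(m_1,\dots,m_k)=0$ whenever two of the $m_i$ agree.

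\emph{Step 3.} Applying $f_n$ to the first factor alone gives vectors
\[
(f_n\tn1)v\in M(x^{2d-1}\tn\Sym^{d^h-1}x\tn x^{g-1}).
\]
By (H3), this space has dimension at most $k-1$. So there is a set $S$ of at most $k-1$ positive integers such that every $f_n$ agrees on $v$ with a linear combination of the $f_m$ for $m\in S$. Since $v$ is symmetric, the same relations hold on each of the $d^h$ factors. Operators on different factors commute, so $v(n_1,\dots,n_k)$ is a linear combination of vectors $v(m_1,\dots,m_k)$ with every $m_i\in S$. All of these vanish, which is a contradiction.
\end{proof}

\begin{defn}
A \emph{$k$-frame} is a sequence of $k$ disjoint terms whose images do not cover $\Ca_r$. Let $V_k$ be the space of $N$-equivariant functions from $k$-frames to $V$.
\end{defn}

By (B2) and (B3), the group $N$ acts transitively on $k$-frames. The stabilizers are open, so $V_k$ is finite-dimensional.

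\begin{lem}\label{lem:frame}
We have $V_K\neq0$ for some $K\geq1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:leg}, there is a largest $K\geq1$ such that $M$ does not kill $\Lambda^Kx$. Put $T(m)=M(\Lambda^Kx\tn x^m)$. Then $T(m)\neq0$ for some $m\geq1$. Indeed, (H2) shows that $\Lambda^Kx\cong\Lambda^K(\Sym^dx)$ is a retract of $\Lambda^Kx\tn x^{(d-1)K}$ in $\QQ$, so the case $m=0$ reduces to this one.

Every constituent of $\Lambda^K\tn\Lambda^2$ either fails to be a hook or has more than $K$ rows. Thus $M$ kills $\Lambda^Kx\tn\Lambda^2x$, and the symmetric groups act trivially on the spaces $T(m)$. In particular, the map $T(m)\to T(m+d-1)$ does not depend on which factor is split.

Choose a nonzero $v\in T(m)$ with $m\geq1$. Given a $K$-frame, extend it to a basis $y$ with $K+m'$ terms, where $m'\geq m$, and take the image of $v$ in $T(m')\subset M(y)\subset V$. This vector does not depend on the ordering of the added terms, and it is unchanged when one of them is split. Any two extensions have a common refinement, so we have defined a nonzero element of $V_K$.
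\end{proof}

\begin{prop}\label{prop:hook}
An irreducible admissible module that kills $S_{(2,2)}x$ is isomorphic to some $J(k,z)$.
\end{prop}

\begin{proof}
Let $k\geq1$ be minimal with $V_k\neq0$. We first show that every $v\in V_k$ is alternating. Suppose that $k\geq2$, select two of the arguments, fix the others, and put
\[
F(t,t')=v(t,t',\dots)+v(t',t,\dots).
\]
Summing $F$ over the two-element sets of children of a term defines an element of $V_{k-1}=0$. By (B3), the sum of $F$ over the two-element subsets of any $d$ available disjoint terms is therefore zero. Apply this to all $d$-element subsets of a set of $d+2$ disjoint terms containing $t$ and $t'$, chosen so as to leave part of $\Ca_r$ uncovered. The matrix of the resulting linear system is the adjacency matrix of the Kneser graph of pairs in a $(d+2)$-element set. Its eigenvalues are $\binom d2$, $1-d$, and $1$. It is invertible, so $F=0$.

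Define an endomorphism $\Phi$ of $V_k$ by
\[
(\Phi v)(t,\dots)=\sum_{t'\text{ a child of }t}v(t',\dots).
\]
If $\Phi v=0$, then applying (B3) to the $d$-element subsets of a set of $d+1$ disjoint terms shows that $v=0$. So $\Phi$ has an eigenvector $v$ with nonzero eigenvalue $1/z$. For each basis $y$ with more than $k$ terms, the rule
\[
e_{t_1}\wedge\dots\wedge e_{t_k}\mapsto v(t_1,\dots,t_k)
\]
defines a map $\Lambda^k\CC^y\to V$. The eigenvalue equation says that these maps are compatible with splitting. We obtain a nonzero homomorphism $\Lambda^kI_z\to V$, which is onto because $V$ is irreducible.
\end{proof}

\section{Modules with boundedly many columns}\label{sec:col}

It remains to treat the second alternative in Proposition \ref{prop:dich}. We first determine the number of columns, and then identify the modules with equivariant sheaves on $\BB$.

\subsection{The number of columns}

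\begin{prop}\label{prop:cols}
Suppose that a nonzero admissible module $M$ kills $\Sym^cx$ for some $c$. Then $d$ is odd and $M$ kills $\Sym^{d+2}x$.
\end{prop}

\begin{proof}
The partitions in $\YY$ have fewer than $c$ columns, and there are infinitely many of them. Let $b\geq1$ be the largest integer such that the length of the $b$th column is unbounded on $\YY$. Then $\YY$ contains every partition with at most $b$ columns. Let $E$ be purely odd of dimension $b$, and put $E'=\Sym^dE$. By the choice of $b$, the function $v_E$ is bounded on $\YY$.

By parts (2) and (3) of Lemma \ref{lem:shapes}, the function $v_{E'}$ is also bounded on $\YY$. The odd part of $E'$ must therefore have dimension at least $b$. Thus $d$ is odd and $\binom bd\geq b$. Conversely, if $S_\lambda E'\neq0$, then some constituent of $S_\lambda\circ\Sym^d$ is nonzero on $E$, so $\lambda\in\YY$. Hence $\YY$ contains every partition with at most $\binom bd$ columns, and $\binom bd\leq b$. It follows that $b=d+1$.

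Suppose that the row $\mu_0=(b+1)$ lies in $\YY$. Choose $\mu_{i+1}\in\YY$ inductively among the constituents of $S_{\mu_i}\circ\Sym^d$. Lemma \ref{lem:shapes}(3) gives $v_E(\mu_i)\geq1$ for all $i$, and also
\[
v_{0|d}(\mu_{i+2})\geq v_{0|1}(\mu_{i+1})\geq v_{0|0}(\mu_i)=|\mu_i| .
\]
Since $v_E$ is bounded on $\YY$, the length of the $b$th column of $\mu_i$ tends to infinity. Therefore $\YY$ contains every partition $\nu$ with $v_E(\nu)\leq1$.

Write $\Omega_n=\bigoplus_\nu S_\nu^{\oplus m_\nu}$, where $m_\nu=\dim\,[\nu]^{W_n}$. Computing the part of $\Omega_n(E\oplus Z)$ that is linear in $Z$ in two ways gives an isomorphism of $GL(E)$-modules
\[
\bigotimes_{i=0}^{n-1}\Sym^{d-1}(\Omega_iE)\ \cong\ \bigoplus_\nu(S_{\nu/(1)}E)^{\oplus m_\nu}.
\]
Only partitions with $v_E(\nu)\leq1$ contribute to the right side, and these satisfy $m_\nu\leq C$ by Proposition \ref{prop:bound}. A given irreducible $S_\kappa E$ arises from at most $b+1$ of them. So every multiplicity is at most $(b+1)C$. This remains true for $SL(E)$, because the module is homogeneous.

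As a representation of $SL(E)$, each $\Omega_iE$ is $E$ or $E^*$. The weights on the left side therefore lie in a ball of radius $O(n)$. There are only polynomially many highest weights in that ball, and Weyl's formula bounds the dimensions of the corresponding irreducibles polynomially in $n$. But the left side has dimension $\binom{d+1}{2}^n$. This contradiction shows that $(d+2)\notin\YY$.
\end{proof}

\subsection{Equivariant sheaves}
Let $d$ be odd, and recall $E$, $E'$, $G$, and $\BB$ from \S\ref{subsec:forms}. By an \emph{equivariant module of class $r$}, we mean an $\mathcal O(\BB)$-module $Q$ with a compatible rational $G$-action, on which each scalar $\zeta$ with $\zeta^{d-1}=1$ acts as $\zeta^{-r}$. The tautological matrix on $\BB$ gives an isomorphism $\Theta:Q\tn E\to Q\tn E'$. Hence
\[
M_Q(x^m)=(Q\tn E^{\tn m})^G
\]
is an $\HH$-module of class $r$, and it kills $\Sym^{d+2}x$.

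\begin{prop}\label{prop:sheaves}
The functor $Q\mapsto M_Q$ is an equivalence from equivariant modules of class $r$ to $\HH$-modules of class $r$ that kill $\Sym^{d+2}x$. The simple objects correspond, without repetition, to the representations $B(\theta,\rho)$ in Theorem \ref{thm:main}(2).
\end{prop}

\begin{proof}
Let $\QQ$ be the quotient of $\HH$ by the tensor ideal generated by $\Sym^{d+2}x$. By Schur--Weyl duality, there is a symmetric monoidal functor from polynomial representations of $G$ to $\QQ$ that sends $E$ to $x$. Here a representation of degree $m$ has parity $m$. We suppress this functor from the notation, so that $s:E\to E'$ is an isomorphism in $\QQ$.

Put $L=\Sym^{d+1}E$. This is the determinant representation, and it is even. Put $U=L^{\tn(d-1)}$. Then
\[
\Sym^{d+1}E'\cong U\tn L\qquad\text{and}\qquad\Omega_2E\cong U\tn E .
\]
In particular, $\Sym^{d+1}(s)$ is an isomorphism $\delta:L\to U\tn L$ in $\QQ$.

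\emph{Step 1: tensoring with $U$ changes nothing.} Call a polynomial representation $F$ \emph{divisible} if $F\cong L\tn F_0$ with $F_0$ polynomial, and in that case put
\[
\gamma_F=\delta\tn1:F\to U\tn F .
\]
Every $G$-map $L\tn F_0\to L\tn F_0'$ has the form $1\tn f$. Thus $\gamma_F$ is well defined and natural for $G$-maps. By naturality with respect to the symmetry, $\gamma$ may be computed on any divisible factor of a tensor product.

The representation $\Omega_2E$ is divisible. Transporting $\gamma$ along $s_2:x\cong\Omega_2E$ gives an isomorphism $x\to U\tn x$. The induced isomorphism $x^m\to U\tn x^m$ does not depend on the factor to which we apply it. For $m\geq2$, it therefore commutes with permutations and with $s$. By Remark \ref{rem:two}, every $\QQ$-module $M$ of class $r$ is naturally isomorphic to $M(U\tn-)$.

\emph{Step 2: constructing $Q$.} For a finite-dimensional rational representation $F$ of $G$, put
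\[
\widetilde M(F)=\colim_kM(U^{\tn k}\tn F).
\]
Here $k$ is large enough that $U^{\tn k}\tn F$ is divisible, and the transition maps are the isomorphisms $\gamma$. Since $G$ is reductive, there is a rational representation $Q$ with $\widetilde M(F)\cong(Q\tn F)^G$ naturally in $F$. The scalars $\zeta$ act on $Q$ as $\zeta^{-r}$, because $M$ has class $r$.

Applying $s\tn1$ to $E\tn(U^{\tn k}\tn F)$ commutes with the transition maps, since these may be computed on the second factor. We obtain an isomorphism $\widetilde M(E\tn F)\to\widetilde M(E'\tn F)$ that is natural in $F$. Equivalently, we obtain a $G$-isomorphism
\[
\Theta:Q\tn E\to Q\tn E' .
\]
Regard $\Theta$ as a matrix with entries in $\End(Q)$. The interchange law for $s\tn1$ and $1\tn s$ says that its entries commute with one another. They then commute with the entries of $\Theta^{-1}$, which in turn commute among themselves. So $\det\Theta$ is invertible, and $Q$ is an equivariant $\mathcal O(\BB)$-module of class $r$.

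By construction, $M_Q\cong M(U\tn-)$, which is isomorphic to $M$ by Step 1. Conversely, if we start with $M=M_Q$, then the transition maps are multiplication by $\det\Theta$, and the construction returns $Q$. This proves the equivalence.

\emph{Step 3: simple objects.} A simple equivariant module $Q$ is generated by a finite-dimensional subrepresentation. Its support is therefore closed, and it contains a closed orbit $Z=G/G_\theta$. Let $\mathcal I$ be the ideal of $Z$. By Nakayama's lemma, $Q/\mathcal IQ\neq0$, so $\mathcal IQ=0$.

Equivariant quasi-coherent sheaves on $G/G_\theta$ are equivalent to rational representations of $G_\theta$, by taking the fiber at $\theta$. Thus the simple objects are indexed by closed orbits together with irreducible fibers $\rho^*$, where $\rho$ has class $r$. For such an object,
\[
M_Q(x^m)=(\rho^*\tn E^{\tn m})^{G_\theta},
\]
which is the module of $B(\theta,\rho)$.
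\end{proof}

\end{document}
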